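\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[left=30mm, right=30mm, top=20mm, bottom=20mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{thmintro*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rkintro}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\pair}[2]{\langle #1, #2^{\vee} \rangle}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Opp}{Opp}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[$2$-spherical twin buildings without automorphisms]{Uncountably many $\mathbf{2}$-spherical twin buildings without automorphisms}
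\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct thick irreducible $2$-spherical twin buildings of every rank at least $3$ which are not Moufang. For almost every $2$-spherical diagram, the two halves of the Kac--Moody building over $\FF_2$ or $\FF_3$ admit $2^{\aleph_0}$ pairwise non-isomorphic twinnings with trivial automorphism group. In rank $3$ we determine exactly which $2$-spherical Kac--Moody buildings satisfy Tits' local-to-global conjecture, and which $2$-spherical Kac--Moody groups over finite fields are finitely presented. We also show that no group of $(4,4,4)$-Kac--Moody type over $\FF_2$ is finitely presented, which answers a question of Bischof.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation and goals}

Thick irreducible spherical buildings of rank at least $3$ are Moufang, because local isometries between them extend to isomorphisms \cite{Ti74}. Tits conjectured in \cite{Ti92} that this local-to-global principle persists for $2$-spherical twin buildings, and his programme for classifying them rests on it. M\"uhlherr and Ronan \cite{MR95} proved the conjecture under Condition (co), which forbids the rank $2$ residues associated with $B_2(2)$, $G_2(2)$, $G_2(3)$ and ${}^2F_4(2)$. Under the same condition, thick irreducible $2$-spherical twin buildings of rank at least $3$ are Moufang \cite[Theorem~8.27]{AB08}, and $2$-spherical Kac--Moody groups over finite fields are finitely presented \cite{AM97}.

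Without (co), the local structure still determines each half of the twin building \cite{BCM21}, and the conjecture holds in the $3$-spherical and affine cases \cite{BM23}. The first counterexample is due to Bischof \cite{Bi25}. He constructed uncountably many RGD-systems of type $(4,4,4)$ over $\FF_2$ and deduced that the Kac--Moody group of this type is not finitely presented.

Twin buildings of RGD-systems are Moufang by construction. It therefore remained possible that every thick irreducible $2$-spherical twin building of rank at least $3$ comes from a group. We show that this is false.

\begin{thmintro*}
In every rank at least $3$ there are $2^{\aleph_0}$ pairwise non-isomorphic, locally finite, thick irreducible $2$-spherical twin buildings with trivial automorphism group.
\end{thmintro*}

\subsection*{Main result}

Let $\Pi$ be a $2$-spherical Dynkin diagram with Coxeter system $(W,S)$. We write $G(\Pi,\FF)$ for a split Kac--Moody group of type $\Pi$ over a field $\FF$, and $\Delta(\Pi,\FF)$ for its twin building. A \emph{triangle} is a subset $J \subseteq S$ with three elements. Its \emph{type} is the unordered triple $(a,b,c)$ of its Coxeter labels. We call $J$
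\begin{itemize}
\item \emph{$2$-flexible} if $\frac1a+\frac1b+\frac1c<1$ and its type is not $(3,3,4)$;
\item \emph{$3$-flexible} if its type is $(2,6,6)$, $(3,4,6)$, $(3,6,6)$, $(4,4,6)$, $(4,6,6)$ or $(6,6,6)$.
\end{itemize}
The proportion of $2$-spherical diagrams containing such triangles tends to $1$ as the rank grows. Our construction rests on the following geometric fact.

\begin{thmintro}\label{thm:A}
(See Theorem~\ref{thm:support}) Let $q\in\{2,3\}$ and suppose that $\Pi$ contains a $q$-flexible triangle. Then there is a root element $g\in G(\Pi,\FF_q)$ such that, in each half of $\Delta(\Pi,\FF_q)$, the chambers moved by $g$ form infinitely many connected components.
\end{thmintro}

Choose a $g$-invariant component $H_{\pm}$ in each half. Replace the codistance $\delta_*(x,y)$ by $\delta_*(gx,y)$ on $H_+\times H_-$, and leave it unchanged elsewhere. The result is again a twinning. Iterating this operation gives our main result.

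\begin{thmintro}\label{thm:B}
(See Theorem~\ref{thm:main}) Let $q\in\{2,3\}$ and suppose that $\Pi$ is connected and contains a $q$-flexible triangle. Then the two halves of $\Delta(\Pi,\FF_q)$ admit $2^{\aleph_0}$ pairwise non-isomorphic twinnings with trivial automorphism group. These twin buildings are locally isometric to $\Delta(\Pi,\FF_q)$, and none of them is Moufang.
\end{thmintro}

\begin{rkintro}
Twin trees without automorphisms were constructed by Ronan and Tits \cite{RT99}. Restricting an automorphism to one side of its fixed set is the idea behind Tits' independence property for trees \cite{Ti70}. The halves of our twin buildings have only spherical rank $2$ residues, and the point of Theorem~\ref{thm:A} is that a fixed set can separate them nevertheless. The underlying reason is that the simple root groups of $B_2(2)$, $G_2(2)$ and $G_2(3)$ do not generate the unipotent group. This defect also drives \cite{Bi25} and the counterexample announced by Abramenko in \cite{Ab04}.
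\end{rkintro}

\subsection*{Consequences}

The separating sets used for Theorem~\ref{thm:A} also obstruct finite presentability, whatever the commutation relations are.

\begin{thmintro}\label{thm:C}
(See Theorem~\ref{thm:FP2}) Let $q\in\{2,3\}$ and let $(G',(U'_\alpha)_{\alpha\in\Phi})$ be an RGD-system of $2$-spherical type whose root groups have order $q$. If the diagram contains a $q$-flexible triangle, then $G'$ is not of type $\mathrm{FP}_2$. In particular, it is not finitely presented.
\end{thmintro}

Thus no group of $(4,4,4)$-Kac--Moody type over $\FF_2$ is finitely presented. This answers a question from the introduction of \cite{Bi25}. Finally, the lists of flexible triangles are sharp.

\begin{thmintro}\label{thm:D}
(See Section~\ref{sec:rank3}) Let $\Pi$ be connected, $2$-spherical and of rank $3$, and let $\FF$ be any field. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
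\item The local-to-global principle holds for $\Delta(\Pi,\FF)$.
\item Every thick twin building locally isometric to $\Delta(\Pi,\FF)$ is Moufang.
\item Either $|\FF|\geq 4$, or $\Pi$ is not $|\FF|$-flexible.
\end{enumerate}
If $\FF$ is finite, they are also equivalent to:
\begin{enumerate}[label=(\roman*), resume]
\item $G(\Pi,\FF)$ is finitely presented.
\end{enumerate}
\end{thmintro}

\begin{rkintro}
The positive part of Theorem~\ref{thm:D} has three cases not covered by \cite{MR95, BM23}: type $(3,3,4)$ over $\FF_2$, and types $(3,3,6)$ and $(2,4,6)$ over $\FF_3$. We do not decide the conjecture for diagrams of rank at least $4$ without flexible triangles, nor for non-split local structures.
\end{rkintro}

\subsection*{Overview}

Section~\ref{sec:prelim} collects background. In Section~\ref{sec:characters} we use hyperbolic trigonometry to construct characters of $U_+$ supported on at most four roots. Section~\ref{sec:separating} turns them into separating sets and proves Theorem~\ref{thm:A}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:main}, Theorem~\ref{thm:C} in Section~\ref{sec:finiteness} and Theorem~\ref{thm:D} in Section~\ref{sec:rank3}.

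\section{Preliminaries}\label{sec:prelim}

Our general reference is \cite{AB08}. All Coxeter systems are $2$-spherical and of finite rank, and all buildings are thick. Isometries preserve types and signs. A set of chambers is \emph{connected} if it is gallery-connected. A set $M$ \emph{separates} two chambers outside $M$ if every gallery between them meets $M$.

\subsection*{Twin buildings}

Let $\Delta_{\pm}$ be buildings of type $(W,S)$ with Weyl distances $\delta_{\pm}$. A \emph{twinning} is a $W$-valued function $\delta_*$ on pairs of chambers from different halves with $\delta_*(y,x)=\delta_*(x,y)^{-1}$ and with the following property. If $\delta_*(x,y)=w$ and $s\in S$, then $\delta_*(x,\cdot)$ takes exactly the values $w$ and $ws$ on the $s$-panel of $y$, and it takes the longer one exactly once. Chambers at codistance $1$ are \emph{opposite}.

Let $E_k(x)$ be the union of the residues of rank $k$ containing $x$. A \emph{local isometry} between twin buildings is a bijective isometry $E_2(x)\cup\{y\}\to E_2(x')\cup\{y'\}$ taking an opposite pair $(x,y)$ to an opposite pair $(x',y')$. The \emph{local-to-global principle} holds for $\Delta$ if every local isometry from $\Delta$ to a twin building extends to an isomorphism.

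The graph $\Opp(\delta_*)$ has the opposite pairs in $\Delta_+\times\Delta_-$ as vertices. Two pairs are joined if they agree in one coordinate and are adjacent in the other. Non-opposition is a bijection between any two opposite panels $P,Q$. By thickness, the opposite pairs in $P\times Q$ therefore span a connected subgraph. For $Y\subseteq\Opp(\delta_*)$ we put
\[ E(Y):=\bigcup_{(x,y)\in Y}E_1(x)\times E_1(y). \]
The next two lemmas are a form of Tits' rigidity argument \cite{Ti92}.

\begin{lemma}\label{lem:opp}
The graph $\Opp(\delta_*)$ is connected.
\end{lemma}
\begin{proof}
Galleries of $\Delta_+$ lift to paths, so it suffices to join pairs $(x,y)$ and $(x,y')$. Let $y_1$ be $s$-adjacent to $y$ and closer to $y'$. By thickness some $x_1$ in the $s$-panel of $x$ is opposite both $y_1$ and $y'$. Then $(x,y)$ is joined to $(x_1,y_1)$, and $(x,y')$ is joined to $(x_1,y')$. Now use induction on the distance from $y$ to $y'$.
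\end{proof}

\begin{lemma}\label{lem:propagation}
Let $\delta_0,\delta_1,\delta_2$ be twinnings of $\Delta_+$ and $\Delta_-$. Let $\phi$ be an automorphism of $\delta_0$ and let $\psi$ be an isomorphism from $\delta_1$ to $\delta_2$. Let $Y\subseteq\Opp(\delta_0)$ be connected, with $\delta_1=\delta_0$ on $E(Y)$ and $\delta_2=\delta_0$ on $\phi E(Y)$. If $\phi=\psi$ on $E_1(x)\cup\{y\}$ for one pair $(x,y)\in Y$, then $\phi=\psi$ on $E_1(x)\cup E_1(y)$ for all $(x,y)\in Y$.
\end{lemma}
\begin{proof}
A chamber in the $s$-panel of $y$ is determined by the chamber in the $s$-panel of $x$ which is not opposite to it. Hence agreement on $E_1(x)\cup\{y\}$, or on $\{x\}\cup E_1(y)$, implies agreement on $E_1(x)\cup E_1(y)$. It follows that agreement passes along the edges of $Y$.
\end{proof}

\subsection*{Kac--Moody groups}

Let $G=G(\Pi,\FF)$ and $\Delta=\Delta(\Pi,\FF)$; see \cite{Ti87}. We identify each real root $\gamma\in\Phi$ with the half-space $\{w\in W\mid w^{-1}\gamma>0\}$. The integers $\pair{\alpha}{\gamma}$ and $\pair{\gamma}{\alpha}$ have the same sign. For $\alpha\neq\pm\gamma$ the two walls cross if and only if the product of these integers is at most $3$. If the walls do not cross, then $\alpha$ is nested with $\gamma$ when $\pair{\alpha}{\gamma}>0$, and with $-\gamma$ otherwise. For $J\subseteq S$ we write $W_J$ and $\Phi_J$ for the corresponding subgroup and subsystem.

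The chambers of the fundamental twin apartment $\Sigma=(\Sigma_+,\Sigma_-)$ are denoted by $w_{\pm}$, so that $\delta_*(v_+,w_-)=v^{-1}w$. We put $c_{\pm}:=1_{\pm}$. A non-trivial element of $U_\gamma$ fixes $w_+$ exactly when $w\in\gamma$, and fixes $w_-$ exactly when $w\notin\gamma$. We use the following standard facts, which hold in every RGD-system \cite[Chapter~8]{AB08}.
\begin{itemize}
\item The group $U_+$ is presented by the positive root groups and the commutation relations of prenilpotent pairs. It is transitive on $\{y\mid\delta_*(c_+,y)=w\}$.
\item The stabilizer of $w_-$ in $U_+$ is $U_w:=\langle U_\gamma\mid 1\in\gamma,\ w\notin\gamma\rangle$. It is the product of these root groups in the order given by a minimal gallery from $1$ to $w$.
\item $U_w$ is simply transitive on $\{x\mid\delta_+(c_+,x)=w\}$ and on $\{y\mid\delta_-(y,w_-)=w\}$.
\end{itemize}
In $G$ the commutator $[U_\alpha,U_\gamma]$ of a prenilpotent pair involves only roots $i\alpha+j\gamma$ with $i,j\geq1$, and it is trivial unless $\alpha+\gamma\in\Phi$. The Chevalley involution interchanges $U_\gamma$ with $U_{-\gamma}$, and $w_+$ with $w_-$.

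\begin{lemma}\label{lem:sum}
If $\alpha$, $\gamma$ and $\eta=\alpha+\gamma$ are real roots and $\pair{\alpha}{\gamma}\geq0$, then $\pair{\alpha}{\eta}=1$.
\end{lemma}
\begin{proof}
Both $\pair{\eta}{\alpha}$ and $\pair{\eta}{\gamma}$ are positive. So $\pair{\alpha}{\eta}$ and $\pair{\gamma}{\eta}$ are positive integers, and their sum is $2$.
\end{proof}

\begin{lemma}\label{lem:nested}
Let $\FF=\FF_q$ with $q\in\{2,3\}$ and let $J$ be $q$-flexible. Suppose that $\alpha,\gamma\in\Phi_J$ are nested and that $[U_\alpha,U_\gamma]\neq1$. Then $q=2$, the type of $J$ is $(2,6,6)$, and $\pair{\gamma}{\alpha}=7$. Moreover, $[U_\alpha,U_\gamma]=U_{\alpha+\gamma}$, and $\alpha+\gamma$ has maximal length in $\Phi_J$.
\end{lemma}
\begin{proof}
The sum $\eta=\alpha+\gamma$ is a root, so the corresponding root groups over $\mathbb{C}$ do not commute either. For complete diagrams, nested root groups commute under Condition (co) \cite[Theorem~C]{Bi22}. Hence $J$ has type $(2,4,6)$ or $(2,6,6)$ and is symmetrizable.

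By Lemma~\ref{lem:sum} we have $\gamma=-r_\eta\alpha$, so $\alpha$ and $\gamma$ have equal length. Thus
\[ m:=|\eta|^2/|\alpha|^2=\pair{\eta}{\alpha}=2+\pair{\gamma}{\alpha}\geq4. \]
This forces $m\in\{6,9\}$, with $\eta$ of maximal length. In particular no other $i\alpha+j\gamma$ with $i,j\geq1$ is a root. The $\alpha$-string through $\gamma$ begins at $\gamma-(m-1)\alpha$, so the structure constant is $\pm m$ \cite{Mo87}. As $q$ does not divide it, we get $q=2$ and $m=9$.
\end{proof}

\subsection*{Extending local isometries}

Let $\Delta=\Delta(\Pi,\FF_q)$ with $q\in\{2,3\}$. A twin building $\Delta'$ is \emph{modelled on} $\Delta$ if it has the same type and its rank $2$ residues are isomorphic to the corresponding residues of $\Delta$. This holds if $\Delta'$ is locally isometric to $\Delta$. A \emph{frame} of $\Delta'$ is an isometry from $E_1(c_+)\cup\{c_-\}$ into $\Delta'$. Every opposite pair of $\Delta'$ is the image of $(c_+,c_-)$ under some frame.

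\begin{lemma}\label{lem:frames}
If $\Delta'$ is modelled on $\Delta$, then every frame $F$ extends to an isometry from $\Delta_+\cup E_2(c_-)$ onto $\Delta'_+\cup E_2(Fc_-)$.
\end{lemma}
\begin{proof}
The main result of \cite{BCM21} states that every local isometry of $2$-spherical twin buildings has such an extension. So we only have to extend $F$ to $E_2(c_+)\cup\{c_-\}$.

Let $R\ni c_+$ be a residue of rank $2$. Its automorphism group is transitive on pairs of opposite chambers. Each of its two panels at $c_+$ has $q-1\leq2$ chambers outside $\Sigma_+$, and diagonal automorphisms permute these arbitrarily and independently. Hence $F$ extends to an isometry on $R\cup\{c_-\}$. The extensions for different $R$ form an isometry, because $\proj_{R'}R=R\cap R'$ for residues $R,R'$ through $c_+$.
\end{proof}

\section{Characters with small support}\label{sec:characters}

\begin{convention}
In Sections~\ref{sec:characters}--\ref{sec:finiteness} we let $q\in\{2,3\}$, $G=G(\Pi,\FF_q)$ and $\Delta=\Delta(\Pi,\FF_q)$, and we fix a $q$-flexible triangle $J\subseteq S$.
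\end{convention}

The chambers of $W_J$ are the triangles of a tessellation of the hyperbolic plane, and we also view roots in $\Phi_J$ as half-planes. Since $W_J$ is cocompact, it can move any half-plane into any other. An \emph{$m$-vertex} is a vertex lying on $m$ walls.

Let $o$ be an interior point of a chamber or an ideal point. Let $L$ be a wall through an $m$-vertex $z$, and let $\theta\leq90^\circ$ be the angle between $L$ and the geodesic from $z$ to $o$. We call $L$ \emph{inner at $z$} if $\theta>180^\circ/m$. If roots containing $o$ are taken as positive, the inner walls are those of the non-simple positive roots of the rank $2$ system at $z$.

If $o$ is ideal, the distance from $z$ to the foot of $o$ on $L$ is $\lambda(\theta):=\log\cot(\theta/2)$. So $L$ is inner at $z$ if and only if this distance is less than $\lambda_m:=\lambda(180^\circ/m)$. Rounded to three decimals,
\[ \lambda_2=0,\qquad \lambda_3=0.549,\qquad \lambda_4=0.881,\qquad \lambda_6=1.317. \]

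Suppose that $o$ lies on no wall through $z$. Let $\alpha$ and $\beta$ be the short and the long simple root at $z$. In the following three situations we call the walls of the two listed roots \emph{linked at $z$}.
\[
\begin{array}{c|c|c|l}
(q,m) & \text{roots} & \text{sum of the two angles} & \text{these are the}\\ \hline
(2,4) & \alpha+\beta,\ 2\alpha+\beta & 135^\circ & \text{inner walls}\\
(2,6) & \alpha+\beta,\ 2\alpha+\beta & 120^\circ & \text{short inner walls}\\
(3,6) & \alpha+\beta,\ 3\alpha+\beta & 90^\circ & \text{walls with } 30^\circ<\theta<60^\circ
\end{array}
\]
Reducing Chevalley's commutator formulas modulo $q$, and using $t^q=t$, gives:
\begin{enumerate}[label=(L)]
\item\label{L} Among the commutators of positive root groups at $z$, the two linked root groups occur only in $[x_\alpha(t),x_\beta(t')]$. There each has coefficient $\pm tt'$.
\end{enumerate}

\begin{definition}
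A \emph{chain} for $o$ is a sequence of distinct walls $L_0,\dots,L_k$ with $k\geq1$ such that $L_{i-1}$ and $L_i$ are linked at a vertex $z_i$ for $1\leq i\leq k$, and such that these are the only instances in which one of the walls is inner at a vertex.
\end{definition}

\begin{lemma}\label{lem:chain}
There are a root $D\in\Phi_J$ and walls $L_0,\dots,L_k$, disjoint from the closed half-plane $D$, which form a chain for every chamber of $D$.
\end{lemma}
\begin{proof}
We find a chain for an ideal point $\xi$, with all inequalities strict. It is then a chain for all $o$ near $\xi$. Indeed, the angles at the $z_i$ and the feet on the $L_i$ vary continuously, and a vertex at distance $d$ from the foot has $\tan\theta\leq1/\sinh d$. So any root $D$ in a small neighbourhood of $\xi$ will do.

If $J$ has type $(a,b,c)$, the edge between an $a$-vertex and a $b$-vertex has length $l=l(a,b,c)$, where
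\[ \cosh l=\frac{\cos(\pi/a)\cos(\pi/b)+\cos(\pi/c)}{\sin(\pi/a)\sin(\pi/b)}. \]

\emph{Case 1: No label is $2$.} As the type is not $(3,3,4)$, the formula shows that every edge at an $m$-vertex is longer than $\lambda_m$. Hence a wall can be inner only at the ends of the edge containing its foot. The length $l$ increases with $c$, and we have:
\[
\begin{array}{c|ccccccc}
(a,b,c) & (4,3,4) & (4,4,3) & (4,6,3) & (6,3,3) & (6,3,4) & (6,4,3) & (6,6,3)\\ \hline
l-\lambda_b & 0.597 & 0.436 & 0.496 & 0.853 & 1.074 & 0.932 & 0.975
\end{array}
\]
Two walls linked at an $a$-vertex form a chain if both angles satisfy $\lambda(\theta)<l-\lambda_b$ for all edges at this vertex. We choose $\xi$ as follows.
\begin{itemize}
\item If $q=2$ and some label is $4$, take $a=4$ and both angles equal to $67.5^\circ$. Here $\lambda(67.5^\circ)=0.403$.
\item If $q=2$ and no label is $4$, take $a=6$ and the angles $50^\circ$ and $70^\circ$. Here $\lambda(70^\circ)<\lambda(50^\circ)=0.763$.
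\item If $q=3$, take $a=6$ and both angles equal to $45^\circ$. Here $\lambda(45^\circ)=0.881$, and the column $(6,3,3)$ does not occur.
\end{itemize}

\emph{Case 2: The type is $(2,6,6)$.} On a wall made of hypotenuses, consecutive $6$-vertices have distance $2\lambda(45^\circ)=1.763$. On a wall made of legs they have distance $2.292$. If $q=2$ and some leg is short at its $6$-vertex, take the angles $50^\circ$ and $70^\circ$ there. This gives a chain of two walls, since $2.292-0.763>\lambda_6$.

Otherwise let $L_1$ be a hypotenuse wall, with the foot of $\xi$ halfway between two consecutive $6$-vertices. Then $L_1$ is inner exactly at these two vertices, with angle $45^\circ$. Let $L_0$ and $L_2$ be the walls linked to it there. If $q=2$, they are hypotenuse walls with angle $75^\circ$, and $1.763-\lambda(75^\circ)=1.498>\lambda_6$. If $q=3$, they are perpendicular to $L_1$, hence leg walls, and $2.292-\lambda(45^\circ)>\lambda_6$. In both cases they are inner at no further vertex.

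\emph{Case 3: The type is $(2,4,6)$, so that $q=2$.} Suppose that the leg at the $6$-vertex is short there. The $6$-vertices on its wall have distance $2\lambda(45^\circ)$, and the chain of three walls from Case~2 works again.

Suppose that the hypotenuse is short at the $6$-vertex. On a hypotenuse wall, $4$-vertices and $6$-vertices alternate at distance $1.146$. On a leg wall through a $4$-vertex, the $4$-vertices have distance $1.317$. Start at a $4$-vertex $z_1$ with a leg wall $L_0$ and a hypotenuse wall $L_1$, both at angle $67.5^\circ$. Following the links, we find:
\[
\begin{array}{c|c|l}
\text{wall} & \text{kind} & \text{inner at (angle, distance to the foot)}\\ \hline
L_0 & \text{leg} & z_1\ (67.5^\circ,\ 0.403)\\
L_1 & \text{hypotenuse} & z_1\ (67.5^\circ,\ 0.403),\quad z_2\ (50.9^\circ,\ 0.743)\\
L_2 & \text{hypotenuse} & z_2\ (69.1^\circ,\ 0.373),\quad z_3\ (49.5^\circ,\ 0.773)\\
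L_3 & \text{leg} & z_3\ (85.5^\circ,\ 0.079)
\end{array}
\]
Here $z_2$ is a $6$-vertex and $z_3$ is a $4$-vertex. There are no other inner incidences, because $1.317-0.403>\lambda_4$ and $1.146+0.373>\lambda_6$.
\end{proof}

For $o\in W$ we put $U(o):=\langle U_\gamma\mid o\in\gamma\rangle$. This is a conjugate of $U_+$.

\begin{proposition}\label{prop:character}
For every $A\in\Phi_J$ there is a finite non-empty set $\Theta\subseteq\Phi_J$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $-\beta\subsetneq A$ for all $\beta\in\Theta$.
\item For every $o\in W_J\setminus A$ there is a homomorphism $\chi\colon U(o)\to\ZZ/q$ which is non-trivial on $U_\gamma$ exactly for $\gamma\in\Theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Translate the configuration of Lemma~\ref{lem:chain} so that $-D\subseteq A$. Let $\Theta$ consist of the roots which contain $D$ and are bounded by some $L_i$. Then (a) holds, and every $o\in W_J\setminus A$ lies in $D$.

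Let $\chi$ vanish on $U_\gamma$ for $\gamma\notin\Theta$. By \ref{L} we can choose non-trivial homomorphisms on the root groups of $L_0,\dots,L_k$, one after the other, so that $\chi$ respects the commutation relations at $z_1,\dots,z_k$. No other commutator $[U_\gamma,U_{\gamma'}]$ of a prenilpotent pair with $o\in\gamma\cap\gamma'$ involves a root of $\Theta$. This is clear unless $\gamma,\gamma'\in\Phi_J$. If the two walls cross, the commutator involves only walls which are inner at the crossing point. If the roots are nested, Lemma~\ref{lem:nested} applies: in type $(2,6,6)$ with $q=2$, every root of $\Theta$ is short at some vertex, and hence not of maximal length. So $\chi$ extends to $U(o)$.
\end{proof}

\section{Separating sets}\label{sec:separating}

For $o\in W$ and a chamber $x\in\Delta_\epsilon$ we put $\rho_o(x):=o\,\delta_*(o_{-\epsilon},x)$. This map sends residues into residues of the same type, and $\rho_o(w_\epsilon)=w$. For a root $A$ we let $M_\epsilon(A,o)$ be the connected component of $\rho_o^{-1}(A)\cap\Delta_\epsilon$ which contains $A_\epsilon:=\{w_\epsilon\mid w\in A\}$.

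\begin{proposition}\label{prop:separation}
For every $A\in\Phi_J$ there is $\beta\in\Phi_J$ with $-\beta\subsetneq A$ such that, for all $o\in W_J\setminus A$ and $w\in W\setminus A$:
\begin{enumerate}[label=(\alph*)]
\item $M_-(A,o)$ separates $w_-$ from $vw_-$ for $1\neq v\in U_\beta$;
\item $M_+(A,o)$ separates $w_+$ from $uw_+$ for $1\neq u\in U_{-\beta}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The Chevalley involution turns (a) into (b). Take $\Theta$ and $\chi$ from Proposition~\ref{prop:character} and let $\beta\in\Theta$. Put $\Omega:=\bigcup_{\gamma\in\Theta}(-\gamma)$ and $M:=M_-(A,o)$.

Every chamber of $\Delta_-$ has the form $ux_-$ with $u\in U(o)$ and a unique $x\in W$. If $x\notin\Omega$, then $\chi$ vanishes on the stabilizer of $x_-$ in $U(o)$. So we may define
\[ h(ux_-):=\chi(u)\ \text{ if } x\notin\Omega,\qquad h(ux_-):=0\ \text{ if } x\in\Omega. \]
If $x,x'\in W$ are adjacent and $\gamma$ is a root with $o,x\in\gamma$ and $x'\notin\gamma$, then the panel through $x_-$ and $x'_-$ is
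\begin{equation}\label{eq:panel}
\{x'_-\}\cup U_\gamma x_-.
\end{equation}
Hence $h$ is constant on every panel whose image under $\rho_o$ misses $\Omega$.

For adjacent chambers $y,y'$ put $f(y,y'):=h(y')-h(y)$ if both lie in $M$, and $f(y,y'):=0$ otherwise. The walls of $\Theta$ do not cross the wall of $A$, so a rank $2$ residue of $W$ which meets $\Omega$ lies in $A$. Therefore each rank $2$ residue of $\Delta_-$ either lies in $M$ or has $f=0$ on it. Thus $f$ sums to zero along closed galleries in rank $2$ residues. Buildings are simply $2$-connected \cite[Theorem~4.3]{Ro89}, so $f$ sums to zero along all closed galleries.

Go from $w_-$ to $(-\beta)_-$ by a gallery in $\Sigma_-$, and return to $vw_-$ along its image under $v$. We have $vM=M$, since $v$ fixes $o_+$ and a chamber of $M$. Every step at which $h$ changes lies in $A_-\cup vA_-\subseteq M$. So the sum of $f$ along this gallery is $\chi(v)\neq0$. Consequently every gallery from $w_-$ to $vw_-$ meets $M$.
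\end{proof}

We want a root element which fixes such a separating set. The next lemma controls the roots outside $\Phi_J$.

\begin{lemma}\label{lem:outside}
There is a constant $d_0$ with the following property. Let $A,B\in\Phi_J$ have gallery distance greater than $d_0$, and let $\gamma\in\Phi_+\setminus\Phi_J$ be such that $-\gamma$ meets $A$. Then either $\pair{\eta}{\gamma}=0$ for all $\eta\in\Phi_J$, or $\pair{B}{\gamma}\geq4$ and $B\subseteq\gamma$.
\end{lemma}
\begin{proof}
Every proper subset of $J$ is spherical. So the grading of the Kac--Moody algebra of type $J$ by the coefficient of one simple root has finite-dimensional components. Hence only finitely many positive roots in $\Phi_J$ have a coefficient less than $4$. Choose $r$ such that none of them contains the $r$-ball about $1$ in $W_J$, and put $d_0:=2r$.

Suppose that the first alternative fails. Choose $x\in W_J$ such that the positive coroot $x^{-1}\gamma^\vee$ has minimal height. Then $\langle\alpha_j,x^{-1}\gamma^\vee\rangle\leq0$ for all $j\in J$, with at least one strict inequality. If $\eta\in\Phi_J$ contains the $r$-ball about $x$, it follows that $\pair{\eta}{\gamma}\leq-4$. As $x\in\eta\cap\gamma$, this gives $-\gamma\subseteq\eta$. Since $-\gamma\not\subseteq-A$, the ball meets $A$. It therefore lies in $-B$, and we can take $\eta=-B$.
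\end{proof}

\begin{proposition}\label{prop:commute}
There are $s\in J$ and $A\in\Phi_J$ with $A\subsetneq-\alpha_s$ such that $U_{\alpha_s}$ commutes with $U_\gamma$ whenever $\gamma\in\Phi_+$ and $-\gamma$ meets $A$.
\end{proposition}
\begin{proof}
If $J$ has a label $2$, choose $s$ such that $\alpha:=\alpha_s$ has maximal length in $\Phi_J$. If not, choose $s$ such that the $s$-edge of the fundamental triangle ends at a $6$-vertex, provided that there is one. Such an edge has length at least $l(6,3,3)>1.4$. Let $p$ be a point near the midpoint of the $s$-edge, and consider the ray from $p$ which enters $-\alpha$ perpendicularly. We may choose $p$ so that the endpoint $\xi$ of this ray is not an endpoint of a wall. Let $A$ be a root in a small neighbourhood of $\xi$, at distance greater than $d_0$ from $\alpha$. Let $\gamma\in\Phi_+\setminus\{\alpha\}$ be such that $-\gamma$ meets $A$.

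Suppose first that $\gamma\in\Phi_J$. Fix a large disc about $p$. If the wall of $\gamma$ misses it, then $-\gamma$ lies close to $\xi$, and so $-\gamma\subseteq-\alpha$. Only finitely many walls meet the disc. If $A$ is small enough and the wall of $\gamma$ is one of them, then the ray passes from $\gamma$ into $-\gamma$. Since the ray leaves $\alpha$ perpendicularly, we get $\pair{\alpha}{\gamma}>0$ in both cases.

If $J$ has a label $2$, then $\alpha+\gamma$ is too long to be a root. Otherwise, by Lemma~\ref{lem:nested}, the groups $U_\alpha$ and $U_\gamma$ can fail to commute only if the two walls cross. As $\pair{\alpha}{\gamma}>0$, they must then cross at a $6$-vertex at an angle of $60^\circ$. The wall of $\gamma$ meets the ray, so this vertex is within distance $\lambda(60^\circ)<0.55$ of $p$. This contradicts the choice of $p$.

Now suppose that $\gamma\notin\Phi_J$. By Lemma~\ref{lem:outside}, $\pair{\alpha}{\gamma}$ is $0$ or at least $4$. Assume that $\eta=\alpha+\gamma$ is a root. Then $\eta\in\Phi_+\setminus\Phi_J$, and $-\eta\supseteq(-\alpha)\cap(-\gamma)$ meets $A$. So $\pair{\alpha}{\eta}$ is also $0$ or at least $4$, contrary to Lemma~\ref{lem:sum}.
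\end{proof}

Fix this $s$, put $\alpha:=\alpha_s$, and let $1\neq g\in U_\alpha$. Let $\Supp(g)$ be the set of chambers moved by $g$. In the $s$-panel $P_\epsilon$ of $c_\epsilon$, the element $g$ moves all chambers except $c_+$, respectively $s_-$. Let $H^0_\epsilon$ be the component of $\Supp(g)\cap\Delta_\epsilon$ which meets $P_\epsilon$. It is $g$-invariant.

\begin{theorem}\label{thm:support}
There are roots $\beta_n\subsetneq\alpha\subsetneq\beta$ and elements $u_n\in U_{\beta_n}$ $(n\geq1)$ and $v\in U_\beta$ such that:
\begin{enumerate}[label=(\alph*)]
\item for each $n$, the elements $g$, $u_n$ and $v$ commute pairwise;
\item $vH^0_-\neq H^0_-$, and $u_nH^0_+\neq H^0_+$ for all $n$;
\item the distance from $c_+$ to $u_nH^0_+$ tends to infinity.
\end{enumerate}
Moreover, $\Supp(g)$ has infinitely many components in each half.
\end{theorem}
\begin{proof}
Let $A$ be as in Proposition~\ref{prop:commute}, and let $\Gamma$ be generated by the groups $U_\gamma$ occurring there. If the panel \eqref{eq:panel}, taken for $o=1$, meets $A_-$, then $x'\in A$ and so $U_\gamma\leq\Gamma$. It follows that $M_-(A,1)\subseteq\Gamma A_-$. As $g$ fixes $A_-$ pointwise and commutes with $\Gamma$, it fixes $M_-(A,1)$ pointwise. Take $\beta$ and $v$ from Proposition~\ref{prop:separation}. Then $v\in\Gamma$, and $M_-(A,1)$ separates $H^0_-$ from $vH^0_-$.

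The same argument applies to roots $A_n\subseteq A$ in $\Phi_J$ whose distance from $1$ tends to infinity. It gives root elements $v_n$ commuting with $g$. The distance from $c_-$ to $v_nH^0_-$ is at least the distance from $1$ to $A_n$.

The Chevalley involution, composed with conjugation by a representative of $s$, maps $U_\gamma$ to $U_{-s\gamma}$. It preserves $U_\alpha=\langle g\rangle$ and interchanges $H^0_+$ and $H^0_-$. Let $u_n\in U_{\beta_n}$ be the image of $v_n$. The distance between the walls of the nested roots $\beta_n$ and $\beta$ tends to infinity. So $u_n$ commutes with $v$ for large $n$, by Lemma~\ref{lem:nested}. Discarding finitely many $n$ finishes the proof.
\end{proof}

\section{Main result}\label{sec:main}

In this section $\Pi$ is connected.

\subsection*{Twisting the codistance}

A \emph{twist} is a triple $(h,H_+,H_-)$, where $h\in G$ and $H_\epsilon$ is an $h$-invariant component of $\Supp(h)\cap\Delta_\epsilon$. The group $G$ acts on twists. A family $\cF$ of twists is \emph{admissible} if no panel meets the sets $H_+$ of two of its members. For $x\in\Delta_+$ and $y\in\Delta_-$ we then define
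\[ \delta_\cF(x,y):=\begin{cases}\delta_*(hx,y) & \text{if } (x,y)\in H_+\times H_- \text{ for some } (h,H_+,H_-)\in\cF,\\ \delta_*(x,y) & \text{otherwise,}\end{cases} \]
and $\delta_\cF(y,x):=\delta_\cF(x,y)^{-1}$.

\begin{lemma}\label{lem:twist}
If $\cF$ is admissible, then $\delta_\cF$ is a twinning of $\Delta_+$ and $\Delta_-$.
\end{lemma}
\begin{proof}
For a twist $(h,H_+,H_-)$ let $h_\epsilon$ be the permutation of $\Delta_\epsilon$ which is $h$ on $H_\epsilon$ and the identity elsewhere. On a panel which meets $H_\epsilon$ it agrees with $h$, because the chambers of that panel outside $H_\epsilon$ are fixed by $h$. So $h_\epsilon$ is an automorphism of the building $\Delta_\epsilon$.

For fixed $x$, the function $\delta_\cF(x,\cdot)$ is either $\delta_*(x,\cdot)$ or $\delta_*(x,h_-^{-1}\,\cdot)$ for one twist. For fixed $y$, we have $\delta_\cF(\cdot,y)=\delta_*(\psi\,\cdot,y)$, where $\psi$ is the product of the $h_+$ over the twists with $y\in H_-$. By admissibility $\psi$ is an automorphism of $\Delta_+$. The defining property of a twinning involves only one variable at a time, so it holds for $\delta_\cF$.
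\end{proof}

With the notation of Theorem~\ref{thm:support}, put
\[ H^n_+:=u_nH^0_+,\qquad H_-:=vH^0_-,\qquad \tau_n:=(g,H^n_+,H_-),\qquad x_n:=u_ns_+,\qquad y_0:=vc_-. \]
Each $\tau_n$ is a twist, and $(x_n,y_0)=u_nv(s_+,c_-)$ lies in $H^n_+\times H_-$. The twist changes the codistance of this pair:
\begin{equation}\label{eq:change}
\delta_*(x_n,y_0)=s,\qquad \delta_*(gx_n,y_0)=\delta_*(gs_+,c_-)=1.
\end{equation}
The next lemma says that each of $x_n$ and $y_0$ can be reached without noticing the twist. Let $K$ be the union of the finitely many apartments $u\Sigma_+$ with $u$ in a simple root group. Let $C$ be the set of chambers within distance $2$ of $K\cup(\Delta_+\setminus H^0_+)$.

\begin{lemma}\label{lem:witness}
There is a finite connected set $Y_n\subseteq\Opp(\delta_*)$ which contains $(c_+,c_-)$, $(u_nc_+,c_-)$ and $(s_+,vs_-)$, such that $E(Y_n)$ lies in $C\times\Delta_-$ and misses $H^n_+\times H_-$.
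\end{lemma}
\begin{proof}
Take a shortest gallery from $1$ to $\beta_n$. It lies in $\alpha$. Each of its steps determines a pair of opposite panels meeting $\Sigma$. Let $Y'$ be the set of opposite pairs in these pairs of panels. The element $u_n$ stabilizes the last pair of panels, so $Y'\cup u_nY'$ is connected. It contains $(c_+,c_-)$ and $(u_nc_+,c_-)$.

The element $g$ stabilizes none of these panels of $\Delta_-$, as it would otherwise fix the projection of $s_-$ onto it. So they lie in $H^0_-$. All of them are stabilized by $u_n$. Hence the second coordinates of $Y'\cup u_nY'$ lie in $H^0_-$. The first coordinates are within distance $1$ of chambers fixed by $g$.

In the same way, a shortest gallery from $s$ to $-\beta$ and the element $v$ give a connected set containing $(s_+,s_-)$ and $(s_+,vs_-)$. Its first coordinates lie in $H^0_+$ and within distance $1$ of $\Sigma_+$.

Let $Y_n$ consist of these two sets and the opposite pairs in $P_+\times P_-$. Every $(x,y)\in Y_n$ has $E_1(x)\subseteq C$, and has $x\in H^0_+$ or $y\in H^0_-$. Distinct components of $\Supp(g)$ are not adjacent, so $E(Y_n)$ misses $H^n_+\times H_-$.
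\end{proof}

\subsection*{The boundary}

Let $X$ be the Davis realization of $\Delta_+$. It is a proper CAT(0) space, with visual compactification $\overline X=X\cup\partial X$. We identify chambers with their centres. An open subset of $\overline X$ is \emph{large} if it meets $\partial X$.

Since $W$ is irreducible, infinite and not affine, $G$ contains two independent rank one isometries of $X$ \cite[Sections~4 and~5]{CF10}. As $G$ is cocompact, the pairs of fixed points of its rank one elements are dense in $\partial X\times\partial X$ \cite[Theorem~1.1]{Ha09}. These elements have north--south dynamics on $\overline X$ \cite[Lemma~III.3.3]{Ba95}. So $G$ can move every closed subset of $\overline X$ which does not contain $\partial X$ into every large open set.

\begin{lemma}\label{lem:small}
Every large open set contains the closure of a $G$-translate of $C$.
\end{lemma}
\begin{proof}
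We need a point of $\partial X$ outside the closure of $C$. The Davis complex of $W_J$ is a plane, so the segment from $c_+$ to $s_+$ extends to a ray in $\Sigma_+$. The $U_+$-orbit of $w_+$ has $q^{\ell(w)}$ elements. Hence this ray has infinitely many $U_+$-translates through $s_+$. They all have the same image under the retraction centred at $c_+$, so each apartment through $c_+$ contains at most one of them. Choose one which lies in none of the apartments forming $K$. Its endpoint $\xi$ is not in the closure of $K$.

The fixed set $X^g$ is closed and convex, and it contains $c_+$ but not $s_+$. So a geodesic from $c_+$ which passes close to $s_+$ never returns to $X^g$. The chambers containing a given point outside $X^g$ form a connected subset of $\Supp(g)$. Therefore all chambers near $\xi$ lie in $H^0_+$. Thus $\xi$ is not in the closure of $C$.
\end{proof}

\begin{lemma}\label{lem:apartment}
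If an automorphism $\phi$ of $\Delta_+$ fixes the boundary of an apartment pointwise, then it fixes the apartment pointwise.
\end{lemma}
\begin{proof}
If $S=J$, pass to the hyperbolic realization. There the apartment is a hyperbolic plane and is the convex hull of its boundary, so the claim is clear.

Let $S\neq J$. Let $x$ be a chamber of the apartment and let $R$ be its $J$-residue. Some ray in $R$ stays at bounded distance from $\phi R$. So the residue $\proj_R(\phi R)$ is infinite, and hence equal to $R$. Thus $R$ and $\phi R$ are parallel, and $\delta_+(x,\phi x)$ normalizes $W_J$. By \cite{De82} the normalizer of $W_J$ is $W_{J\cup J^\perp}$, where $J^\perp$ consists of the generators commuting with $J$. As $\Pi$ is connected, $J\cup J^\perp\neq S$.

Let $I\subsetneq S$ be minimal such that $\delta_+(x,\phi x)\in W_I$ for all $x$ in the apartment. Suppose that $I\neq\emptyset$. Choose non-commuting generators $t\in I$ and $r\notin I$, and a chamber $x$ such that $t$ occurs in $w=\delta_+(x,\phi x)$. Then $\ell(rwr)=\ell(w)+2$. So the $r$-neighbour $x'$ of $x$ in the apartment has $\delta_+(x',\phi x')=rwr\notin W_I$, a contradiction.
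\end{proof}

\begin{lemma}\label{lem:moves}
Let $V$ be a large open set and let $\delta_0$ be a twinning with $\delta_0(x,\cdot)=\delta_*(x,\cdot)$ for all chambers $x\in V$. Then every automorphism $\phi\neq1$ of $\delta_0$ moves a point of $V\cap\partial X$.
\end{lemma}
\begin{proof}
Suppose that $\phi$ fixes $V\cap\partial X$ pointwise. After a translation, Lemma~\ref{lem:small} allows us to assume that $V$ contains the closure of $K$. By Lemma~\ref{lem:apartment}, $\phi$ fixes $K$ pointwise, and $K$ contains $\Sigma_+$ and $E_1(c_+)$. Let $w=\delta_-(c_-,\phi c_-)$. As $\delta_*(w_+,c_-)=w^{-1}$, we have $\delta_*(w_+,\phi c_-)=1$. These two codistances are equal because $\phi$ fixes $w_+$. So $\phi$ fixes $c_-$, and $\phi=1$ by Lemmas~\ref{lem:opp} and~\ref{lem:propagation}.
\end{proof}

\subsection*{Removing all automorphisms}

A \emph{stage} is a pair $(\cF,V)$ consisting of a finite admissible family $\cF$ and a large open set $V$. We require that $V$ misses $E_2(c_+)$ and every panel which meets the set $H_+$ of a member of $\cF$.

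A \emph{completion} of $(\cF,V)$ is a twinning $\delta_{\cF'}$, where $\cF'\supseteq\cF$ is admissible and the sets $H_+$ of the new twists lie in $V$. It agrees with $\delta_\cF$ outside $V\times\Delta_-$. A stage $(\cF',V')$ \emph{refines} $(\cF,V)$ if $\cF'$ is such a family and $V'\subseteq V$. Put $E:=E_1(c_+)\cup\{c_-\}$.

\begin{proposition}\label{prop:refine}
Let $(\cF,V)$ be a stage.
\begin{enumerate}[label=(\alph*)]
\item Let $\iota\colon E\to\Delta$ be a map other than the inclusion. Then there is a refinement none of whose completions has an automorphism extending $\iota$.
\item There are two refinements such that no isomorphism from a completion of the first to a completion of the second is the identity on $E$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $\iota$ does not extend to an automorphism of $\delta_\cF$. By local finiteness there is $N$ such that $\iota$ does not extend to an isometry from the $N$-balls about $c_{\pm}$ onto the $N$-balls about $\iota c_{\pm}$. It then suffices to remove these finitely many chambers from $V$. So in case (a) we may assume that $\iota$ extends to an automorphism $\phi\neq1$ of $\delta_\cF$. In case (b) we put $\phi:=1$.

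Choose disjoint large open sets $V',V''\subseteq V$. In case (a) we arrange, by Lemma~\ref{lem:moves}, that $\phi V'\cap V'=\emptyset$. Choose $h\in G$ with $hC\subseteq V'$. Then $\delta_\cF=\delta_*$ on $E(hY_n)$ for every $n$. Let $Y'$ be a path in $\Opp(\delta_\cF)$ from $(c_+,c_-)$ to $h(c_+,c_-)$. By Theorem~\ref{thm:support}(c) we can choose $n$ such that $E(Y')\cup\phi E(Y')$ misses $hH^n_+\times\Delta_-$. Put $Y:=Y'\cup hY_n$. Remove finitely many chambers from $V''$ so that $E(Y)\cup\phi E(Y)$ misses $V''\times\Delta_-$.

Both $(\cF\cup\{h\tau_n\},V'')$ and $(\cF,V'')$ refine $(\cF,V)$. Let $\delta_1$ be a completion of the first. Let $\delta_2:=\delta_1$ in case (a), and let $\delta_2$ be a completion of the second in case (b). By Lemma~\ref{lem:witness} and our choices,
\[ \delta_1=\delta_\cF\ \text{ on } E(Y),\qquad \delta_2=\delta_\cF\ \text{ on } \phi E(Y)\cup\{\phi(hx_n,hy_0)\}. \]
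In case (a) the second equality uses that $\phi(hC)$ misses $V'\supseteq hH^n_+$.

Suppose that an isomorphism $\psi$ from $\delta_1$ to $\delta_2$ agrees with $\phi$ on $E$. We have $x_n\in E_1(u_nc_+)$ and $y_0\in E_1(vs_-)$. So Lemma~\ref{lem:propagation} shows that $\psi$ and $\phi$ agree at $hx_n$ and at $hy_0$. Hence
\[ \delta_1(hx_n,hy_0)=\delta_2(\phi hx_n,\phi hy_0)=\delta_\cF(\phi hx_n,\phi hy_0)=\delta_\cF(hx_n,hy_0). \]
By \eqref{eq:change} the left side is $1$ and the right side is $s$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
There are $2^{\aleph_0}$ pairwise non-isomorphic twinnings of $\Delta_+$ and $\Delta_-$ which have trivial automorphism group and agree with $\delta_*$ on $E_2(c_+)\times\Delta_-$.
\end{theorem}
\begin{proof}
Enumerate the maps $E\to\Delta$ other than the inclusion as $\iota_1,\iota_2,\dots$. Starting from $(\emptyset,\overline X\setminus E_2(c_+))$, build a binary tree of stages. At level $k$, apply Proposition~\ref{prop:refine}(a) to $\iota_k$ and then branch by Proposition~\ref{prop:refine}(b). The union of the families along an infinite branch is admissible. Its twinning is a completion of every stage on the branch, so it has no non-trivial automorphism.

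No isomorphism between the twinnings of two different branches is the identity on $E$. So isomorphisms from different branches to one fixed twinning have different restrictions to $E$. Hence every isomorphism class contains only countably many branches.
\end{proof}

\section{Finiteness properties}\label{sec:finiteness}

The definitions of $\rho_o$ and $M_\epsilon(A,o)$ make sense in every twin building with a marked twin apartment. The following lemma holds in this generality.

\begin{lemma}\label{lem:product}
Let $A,B$ be roots, let $a\in A$ and $b\in B$, and let $Z\leq W$ be the subgroup stabilizing both $A$ and $B$. Suppose that $Z$ contains every reflection whose wall has a panel meeting $A$ and a panel meeting $B$. Then
\[ \delta_*(x,y)\in\rho_b(x)^{-1}Z\rho_a(y)\qquad\text{for all } x\in M_+(A,b),\ y\in M_-(B,a). \]
In particular, $\ell(\delta_*(x,y))$ is at least the distance between $A$ and $B$.
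\end{lemma}
\begin{proof}
The formula holds if $x=a_+$ or $y=b_-$. Both sets are connected. So by induction it suffices to deduce the formula for $(x',y')$ from the formula for $(x,y)$, $(x',y)$ and $(x,y')$, where $x'$ is $r$-adjacent to $x$ and $y'$ is $t$-adjacent to $y$. Write
\[ \rho_b(x)=e,\quad \rho_b(x')=er^i,\quad \rho_a(y)=f,\quad \rho_a(y')=ft^j,\quad d:=\delta_*(x,y)=e^{-1}zf, \]
with $i,j\in\{0,1\}$ and $z\in Z$.

If $ere^{-1}\in Z$, then $re^{-1}Z=e^{-1}Z$, and the claim follows from $\delta_*(x',y')\in\langle r\rangle\delta_*(x,y')$. The case $ftf^{-1}\in Z$ is symmetric.

Otherwise the formula forces $\delta_*(x',y)=r^id$ and $\delta_*(x,y')=dt^j$. Moreover $rd\neq dt$, for otherwise the panels $\{e,er\}$ and $\{zf,zft\}$ would lie in one wall and $ere^{-1}$ would belong to $Z$. Hence $\delta_*(x',y')\in\langle r\rangle dt^j\cap r^id\langle t\rangle=\{r^idt^j\}$, as required.
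\end{proof}

\begin{theorem}\label{thm:FP2}
Let $(G',(U'_\gamma)_{\gamma\in\Phi})$ be an RGD-system of type $(W,S)$ whose root groups have order $q$. Then $G'$ is not of type $\mathrm{FP}_2$.
\end{theorem}
\begin{proof}
By the classification of finite Moufang polygons \cite{TW02}, the twin building $\Delta'$ of $G'$ is modelled on $\Delta$ for a suitable choice of $\Pi$. We write $w_{\pm}$ also for the chambers of its fundamental twin apartment.

Suppose that $G'$ is of type $\mathrm{FP}_2$. It has a finite generating set consisting of the groups $U'_{\pm\alpha_t}$ $(t\in S)$ and of elements fixing $c_+$ and $c_-$. The first homology of the Cayley graph is generated by the loops of length at most some $N\geq1$. The map $h\mapsto(hc_+,hc_-)$ sends adjacent vertices of the Cayley graph to equal or adjacent opposite pairs.

\emph{Step 1: Two separating sets.} Take a line in the hyperbolic plane which is not a wall. Choose $A,B\in\Phi_J$ in small neighbourhoods of its endpoints, so that their distance exceeds $N$ and $d_0$ and no wall of $\Phi_J$ meets both closed half-planes. Suppose that the wall of $\gamma\in\Phi_+$ has a panel meeting $A$ and a panel meeting $B$. Then $\gamma\notin\Phi_J$, and $-\gamma$ meets both $A$ and $B$. By Lemma~\ref{lem:outside} the reflection $r_\gamma$ fixes every root of $\Phi_J$. So Lemma~\ref{lem:product} applies.

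Let $\beta_A,\beta_B$ be the roots given by Proposition~\ref{prop:separation}. Choose $a\in-\beta_A$ and $b\in-\beta_B$ in $W_J$. After a translation by $W_J$ we may assume that $1\notin A\cup B$ and that $1$ lies on a minimal gallery from $a$ to $b$. Form $M_+:=M_+(A,b)$ and $M_-:=M_-(B,a)$ in $\Delta'$. All codistances between $M_+$ and $M_-$ have length greater than $N$. The groups
\[ Q_a:=\langle U'_\gamma\mid a\in\gamma,\ 1\notin\gamma\rangle,\qquad Q_b:=\langle U'_\gamma\mid 1\in\gamma,\ b\notin\gamma\rangle \]
fix $a_+$ and $b_-$, and $Q_aQ_b$ is a group. Moreover $Q_a$ fixes $c_-$, and $Q_b$ fixes $c_+$.

In $\Delta$, the set $M_+(A,b)$ separates two chambers of $\{x\mid\delta_+(x,a_+)=a\}$, by Proposition~\ref{prop:separation}. Lemma~\ref{lem:frames} gives an isometry $\Delta_+\cup\{b_-\}\to\Delta'_+\cup\{b_-\}$. After composing it with an element of $G'$ fixing $b_-$, we may assume that it maps $a_+$ to $a_+$. So the same separation holds in $\Delta'$, where $\{x\mid\delta_+(x,a_+)=a\}=Q_ac_+$. Hence $M_+$ separates $c_+$ from $uc_+$ for some $u\in Q_a$. Symmetrically, $M_-$ separates $c_-$ from $vc_-$ for some $v\in Q_b$.

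\emph{Step 2: A winding number.} Let $\sigma_\epsilon$ be $0$ on $M_\epsilon$, let it be $1$ on the component of $c_\epsilon$ in $\Delta'_\epsilon\setminus M_\epsilon$, and let it be $-1$ elsewhere. The map $h\mapsto(\sigma_+(hc_+),\sigma_-(hc_-))$ sends the Cayley graph to the $8$-cycle $\{-1,0,1\}^2\setminus\{(0,0)\}$. So every loop has a winding number. A loop with non-zero winding number has vertices $h,h'$ with $hc_+\in M_+$ and $h'c_-\in M_-$, and hence has length greater than $N$. By the choice of $N$, all winding numbers vanish.

\emph{Step 3: A loop with non-zero winding number.} We claim that every element of $Q_a$ is represented by a word all of whose prefixes $p$ satisfy $\rho_a(pc_-)\notin B$. As $Q_a$ preserves $\rho_a$, it suffices to treat root elements. Let $a=t_1\cdots t_k$ be reduced. The root elements of $Q_a$ have the form $nzn^{-1}$, where $z\in U'_{-\alpha_{t_i}}$ and $n=n_1\cdots n_{i-1}$, with $n_j$ a word in $U'_{\pm\alpha_{t_j}}$ representing $t_j$. Each prefix of $nz$ maps $c_-$ into a panel of the corresponding gallery from $c_-$ to $a_-$. The other prefixes are translates of these by $nzn^{-1}$. The gallery avoids $B$, because roots are convex. This proves the claim.

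Since $Q_b$ also preserves $\rho_a$, the function $\sigma_-$ is constant along such a word when it is read from any vertex in $Q_b$. The symmetric statement holds for words representing elements of $Q_b$. Write $uv'=vu'$ with $u'\in Q_a$ and $v'\in Q_b$, and use such words to form a loop
\[ 1\longrightarrow u\longrightarrow uv'=vu'\longrightarrow v\longrightarrow1. \]
On its four sides we have, in turn, $\sigma_-=1$, $\sigma_+=-1$, $\sigma_-=-1$ and $\sigma_+=1$. So its winding number is $\pm1$, contrary to Step~2.
\end{proof}

\section{The local-to-global principle in rank $3$}\label{sec:rank3}

\begin{convention}
In the next two propositions, $G=G(\Pi,\FF_q)$ is of type $(3,3,4)$ with $q=2$, or of type $(3,3,6)$ or $(2,4,6)$ with $q=3$.
\end{convention}

We adapt the methods of \cite{AM97} and \cite{MR95, Ti92}. Let $T$ be the standard torus of $G$ and let $N$ be the stabilizer of $\Sigma$. For $I\subsetneq S$ put $L_I:=T\langle U_{\pm\alpha_i}\mid i\in I\rangle$. These groups are finite.

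\begin{proposition}\label{prop:CT}
The group $G$ is the direct limit $\widetilde G$ of the groups $L_I$. In particular, it is finitely presented.
\end{proposition}
\begin{proof}
The group $N$ is the direct limit of the groups $N\cap L_I$, so it lifts to $\widetilde G$. Conjugating the simple root groups by $N$ gives lifts $\widetilde U_\gamma$ of all root groups. They are well defined, because consecutive panels of a wall lie in a rank $2$ residue. Call $w\in W$ \emph{good} if $\widetilde U_w:=\langle\widetilde U_\gamma\mid 1\in\gamma,\ w\notin\gamma\rangle$ maps injectively to $G$, and \emph{bad} otherwise. If all elements are good, then Tits' defining relations \cite{Ti87} hold in $\widetilde G$, and we are done.

Elements of proper standard parabolic subgroups are good, and so are prefixes of good elements. By the Chevalley involution, inverses of good elements are good. Let $|I|=2$, let $r_I$ be the longest element of $W_I$, and let $w_0$ be shortest in $w_0W_I$. We have the following rule.
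\begin{enumerate}[label=(G)]
\item\label{G} If $x_1,x_2\in W_I$ satisfy $\langle U_{x_1},U_{x_2}\rangle=U_{r_I}$, and if $w_0x_1$ and $w_0x_2$ are good, then every element of $w_0W_I$ is good.
\end{enumerate}
Indeed, $\widetilde U_{w_0}$ permutes with the $w_0$-conjugates of $\widetilde U_{x_1}$ and $\widetilde U_{x_2}$, and hence with the $w_0$-conjugate of $\widetilde U_{r_I}$. So $|\widetilde U_{w_0r_I}|\leq q^{\ell(w_0r_I)}$.

Write $S=\{r,s,t\}$, where $m_{rt}$ is the largest label. For $I\neq\{r,t\}$ the two simple root groups generate $U_{r_I}$. For $I=\{r,t\}$, the commutator formulas show that the simple root groups and either one of the two linked root groups generate $U_{r_I}$ modulo its derived subgroup. Hence $U_{r_I}=\langle U_t,U_{rt}\rangle=\langle U_r,U_{tr}\rangle$.

Suppose that there are bad elements, and let $n$ be their least length. By \ref{G}, every reduced word of a bad element of length $n$ ends in $rt$ or $tr$. Take such an element $w$, and let $w_0\neq1$ be shortest in $wW_{\{r,t\}}$. By \ref{G} both $w_0rt$ and $w_0tr$ are bad, so both have length $n$. Write $w_0=w_1s$ with $\ell(w_1)<\ell(w_0)$.

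In type $(2,4,6)$ we may assume that $s$ commutes with $r$. Then $w_0rt=w_1rst$ ends in $st$, which is impossible. In the other two types $m_{sr}=m_{st}=3$. If $w_1\neq1$, we may assume that $w_1=w_2t$ is reduced. Then $w_0tr=w_2stsr$ ends in $sr$, which is impossible. If $w_1=1$, then $(str)^{-1}=rts$ is bad of length $n$ and ends in $ts$, which is again impossible.
\end{proof}

\begin{proposition}\label{prop:LG}
The local-to-global principle holds for $\Delta=\Delta(\Pi,\FF_q)$.
\end{proposition}
\begin{proof}
Let $\phi$ be a local isometry from $\Delta$ to $\Delta'$. We may assume that its domain is $E_2(c_+)\cup\{c_-\}$. We construct an action of $G$ on the frames of $\Delta'$.

Let $I\subsetneq S$ and let $R_{\pm}$ be the $I$-residue of $c_{\pm}$. By Lemma~\ref{lem:frames}, a frame $F$ extends to an isometry $\widehat F$ on $\Delta_+\cup R_-$. Let $(x,y)\in R_+\times R_-$ be opposite. The restriction of $\widehat F$ to $E_1(x)\cup\{y\}$ determines $\widehat F$ on $E_2(x)$, by rigidity in the rank $2$ residues \cite[Theorem~5.205]{AB08}. It also determines $\widehat F$ on $E_1(y)\cap R_-$. The opposite pairs in $R_+\times R_-$ are connected by Lemma~\ref{lem:opp}. So all these restrictions are determined by $F$. For $l\in L_I$ we may therefore define $F\cdot l$ as the restriction of $\widehat F\circ l$ to $E_1(c_+)\cup\{c_-\}$. This gives compatible right actions of the groups $L_I$. By Proposition~\ref{prop:CT} they extend to $G$.

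Let $w^F_{\pm}$ be the chambers of the twin apartment spanned by $Fc_+$ and $Fc_-$. If $n\in N$ represents $w$, then $F\cdot n$ maps $c_{\pm}$ to $w^F_{\pm}$, by induction on $\ell(w)$.

We claim that $(F\cdot u)(c_+)=F(c_+)$ for every frame $F$ and every $u$ in the stabilizer $TU_+$ of $c_+$. It suffices to treat $u=nzn^{-1}$, where $z\in U_{\alpha_t}$ and $n$ represents $w$ with $\ell(wt)>\ell(w)$. The frame $F\cdot nz$ maps $(c_+,c_-)$ to an opposite pair $(w^F_+,y)$, with $y$ in the $t$-panel of $w^F_-$. Thus $y\neq(wt)^F_-$, and so
\[ \delta_*(Fc_+,y)=w=\delta_+(Fc_+,w^F_+). \]
Hence $Fc_+$ lies in the twin apartment spanned by $w^F_+$ and $y$, at Weyl distance $w^{-1}$ from $w^F_+$. This proves the claim. The same holds with the signs exchanged.

Now let $F$ be the restriction of $\phi$. By the claim, $\Psi(hc_{\pm}):=(F\cdot h)(c_{\pm})$ is a well-defined map $\Delta\to\Delta'$. It is an isometry on each twin apartment $h\Sigma$, and hence an isometry. It maps panels onto panels, so it is onto. It agrees with $\phi$ on $E_1(c_+)\cup\{c_-\}$, and hence on $E_2(c_+)$ by rigidity.
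\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Condition (i) implies (ii), since $\Delta(\Pi,\FF)$ is Moufang. By Theorem~\ref{thm:main}, (ii) implies (iii). By Theorem~\ref{thm:FP2}, (iv) implies (iii).

Assume (iii). We have to prove (i), and (iv) when $\FF$ is finite. If Condition (co) holds, this is contained in \cite{MR95} and \cite{AM97}. If $\Pi$ is spherical or affine, then (i) holds by \cite{Ti74, BM23}. In these cases (iv) is trivial or follows from Allcock's finite presentation of the affine Steinberg group \cite{Al16}. The remaining cases are the three treated in Propositions~\ref{prop:CT} and~\ref{prop:LG}.
\end{proof}

\end{document}
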